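# Tree uniqueness implies uniqueness and rapid mixing for ferromagnetic Ising models in an external field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ferromagnetic Ising model in a homogeneous field has a unique Gibbs measure on every graph of maximal degree $\Delta$ whenever it has a unique Gibbs measure on the $\Delta$-regular tree. This answers the ferromagnetic case of a question of Sly on two-spin systems. We also prove that, for all fields beyond the critical field of the tree, Glauber dynamics mixes in $O(n\log n)$ steps on every such graph with $n$ vertices. This threshold is sharp. The proofs start from spatially inhomogeneous boundary laws, built shell by shell going backwards from the free state. An expansion around them shows that every boundary condition is screened within a bounded distance.

**Key words.** Ising model, boundary law, tree uniqueness threshold, Glauber dynamics, random currents.

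## 1 Introduction

Among graphs of a given degree, the regular tree is often expected to be the one on which a phase transition occurs most easily. Weitz [We06] confirmed this for the hard-core model. His result was extended to antiferromagnetic two-spin systems, inside their uniqueness region, in [SST14] and [LLY13]. By contrast, Sly [Sl08] found a system with more spin values which is unique on the regular tree but not on another graph of the same degree. He left open whether this can happen with two spin values.

The remaining case is the ferromagnetic one, which on a regular graph is the Ising model in a homogeneous field $h$. Let us recall the situation on the $\Delta$-regular tree. There is a critical inverse temperature $\beta_c$ and a critical field $h_c(\beta,\Delta)$, and uniqueness holds if and only if $\beta\le\beta_c$ or $|h|>h_c$ ([Ge11, Theorem 12.31]). For $\beta>\beta_c$, Weitz's comparison with the tree gives less than this. It requires decay of correlations under arbitrary pinning of spins, and pinned spins may cancel the field (see the discussion in [Sl08]).

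There is a dynamical version of the question. Mossel and Sly [MS13] proved that Glauber dynamics mixes in $O(n\log n)$ steps on all graphs of maximal degree $\Delta$ if $\beta<\beta_c$. For $\beta>\beta_c$ the picture is known on *random* regular graphs. There the mixing time is $O(n\log n)$ for $|h|>h_c$ by [CHK21], and exponential for $|h|<h_c$ by [KPPY24]. On general graphs, rapid mixing has been obtained for larger fields, by methods which tolerate arbitrary pinning, see [CLV20], [KPPY24]. The window down to $h_c$ is left open in [KPPY24], and to our knowledge it has remained open. Other algorithms are efficient at all nonzero fields ([JS93], [FGW23], [CZ23]), but they do not decide this question.

### 1.1 Main statement

Informally, our result reads as follows.

*Beyond the critical field of the $\Delta$-regular tree, the ferromagnetic Ising model on any graph of maximal degree $\Delta$ has a unique Gibbs measure, and its Glauber dynamics relaxes at a rate independent of the graph, see Theorems 1–3.*

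No assumption on girth, expansion or growth is made.

### 1.2 Ideas of the proof

Our construction resembles one of Henning and Külske [HK21]. They look beyond the fixed points of the boundary law recursion. By following the recursion backwards near the free state, they obtain boundary laws which change from one shell of the tree to the next. They use these laws to construct new states on trees. We use other shell-dependent laws to rule out states on graphs with cycles.

**Backward trajectories and screening.** For $h>h_c$ the recursion has no fixed point with nonpositive magnetization. Its backward trajectory from the free law is therefore finite: it runs to the frozen minus state in a bounded number of steps. We follow this route at a slower pace, on the shells around a set $\Lambda$. On any graph this produces an exact inhomogeneous boundary law for a field smaller than $h$. It is free on $\Lambda$, and all its magnetizations are nonpositive.

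We then expand the true measure around this law. The expansion is the loop series of [CC06]. Its terms have a definite sign for the reason found by Pearce [Pe81] in the mean-field setting and by Sudderth, Wainwright and Willsky [SWW07] in the Bethe setting. It follows that any boundary condition, even the minus one, acts on $\Lambda$ through a weight with nonnegative Fourier coefficients. Random currents show that such a weight has little influence deep inside $\Lambda$. This gives uniqueness. The way the field cuts off long current clusters is familiar, compare [Ot20] and [CZ23].

**From screening to dynamics.** Balls may grow too fast for this decay to imply rapid mixing directly. We replace them by neighborhoods of explored clusters of size $k$. The volume of such a neighborhood is linear in $k$, while the total weight of the clusters is exponentially small in $k$, and screening shows that boundary conditions cannot destroy this gain. The outcome is a covariance inequality for increasing functions, which we integrate along the dynamics.

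Section 2 fixes notation. Section 3 constructs the boundary laws and states the screening property. Section 4 contains the main results and the steps leading to them, and Section 5 gives applications. All proofs are collected in Section 6.

## 2 Definitions

### 2.1 Gibbs measures and Glauber dynamics

Let $G=(V,E)$ be a connected graph, finite or infinite, with degrees at most $\Delta$, where $\Delta\ge3$. For $S\subset V$ let $N_j(S)$ be the set of vertices at distance at most $j$ from $S$. We write $B_j(v)=N_j(\{v\})$ and $\partial S=N_1(S)\setminus S$. For $\sigma\in\{-1,1\}^V$ put $\sigma_A=\prod_{x\in A}\sigma_x$. In particular $\sigma_e=\sigma_x\sigma_y$ for an edge $e=\{x,y\}$.

Fix $\beta>0$ and fields $(h_x)_{x\in V}$. For finite $\Lambda$, the free measure $\mu_\Lambda$ has weights proportional to
$$\exp\Big(\beta\sum_{e\subset\Lambda}\sigma_e+\sum_{x\in\Lambda}h_x\sigma_x\Big).$$
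The measure $\mu_\Lambda^\xi$ also includes the interaction with a configuration $\xi$ outside $\Lambda$. Gibbs measures are defined by the DLR equations for these kernels. If $G$ is finite we write $\mu=\mu_V$. The norm $\|\cdot\|$ is the supremum norm.

In continuous-time Glauber dynamics each spin is resampled at rate one from its conditional law given the others. In discrete time one uniformly chosen spin is resampled per step. Both dynamics preserve stochastic order and admit a monotone coupling.

### 2.2 Boundary laws and the critical field

Put $\theta=\tanh\beta$ and $\varphi(z)=\operatorname{artanh}(\theta\tanh z)$. This function is odd, increasing, and concave on $[0,\infty)$. It satisfies $|\varphi|\le\beta$ and $|\varphi'|\le\theta$.

In logarithmic coordinates, a *boundary law* [Za83] for a field $\tilde h$ is a family $(z_{xy})$, indexed by oriented edges, such that
$$z_{xy}=\tilde h_x+\sum_{w\sim x,\ w\neq y}\varphi(z_{wx}).\tag{1}$$
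The free law is $z\equiv0$. The critical field is
$$h_c(\beta,k)=\max_{y\ge0}\big[(k-1)\varphi(y)-y\big].$$
It is nonnegative and nondecreasing in $k$, and it vanishes if and only if $(k-1)\theta\le1$. Accordingly $\beta_c$ is given by $(\Delta-1)\tanh\beta_c=1$.

Our hypothesis is that, for some $\varepsilon>0$,
$$h_x\ge h_c(\beta,\deg x)+\varepsilon\qquad\text{for all }x\in V.\tag{A}$$
We will use the constants
$$\eta=\frac{\varepsilon}{\Delta\cosh^2\beta},\qquad r=1+\Big\lceil\frac{\Delta\beta}{\eta}\Big\rceil,\qquad \kappa=\frac1{\cosh^{2}\varepsilon}.$$

### 2.3 Correlation inequalities and random currents

A function is of *positive type* if it is a linear combination of the $\sigma_A$ with nonnegative coefficients. We use two standard inequalities. By the FKG inequality, increasing functions are positively correlated under $\mu_\Lambda$. For nonnegative couplings and fields, Griffiths' inequalities give $\mu_\Lambda(\sigma_A)\ge0$ and $\mu_\Lambda(\sigma_A\sigma_B)\ge\mu_\Lambda(\sigma_A)\mu_\Lambda(\sigma_B)$.

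A *current* $\mathbf n$ on $\Lambda$ assigns nonnegative integers to the edges and vertices of $\Lambda$. It has weight
$$w(\mathbf n)=\prod_e\frac{\beta^{\mathbf n_e}}{\mathbf n_e!}\prod_x\frac{h_x^{\mathbf n_x}}{\mathbf n_x!}.$$
Its source set $\partial\mathbf n$ consists of the $x$ for which $\mathbf n_x+\sum_{e\ni x}\mathbf n_e$ is odd. Expanding the exponential shows that $\mu_\Lambda(\sigma_A)$ is the total weight of $\{\partial\mathbf n=A\}$ divided by that of $\{\partial \mathbf n=\emptyset\}$.

Let $\mathbf P^A$ be the law of two independent currents, sampled proportionally to $w$, with $\partial\mathbf n=A$ and $\partial\mathbf n'=\emptyset$. An edge is *open* if $\mathbf n_e+\mathbf n'_e>0$, and a vertex is *marked* if $\mathbf n_x+\mathbf n'_x>0$. Clusters are the components formed by open edges. For disjoint $A,B$, the switching lemma ([GHS70], [Ai82]) states that
$$\mu_\Lambda(\sigma_A)\,\mu_\Lambda(\sigma_B)=\mu_\Lambda(\sigma_A\sigma_B)\,\mathbf P^{A\cup B}(\mathcal F_B).\tag{2}$$
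Here $\mathcal F_B$ is the event that every cluster contains a marked vertex or an even number of points of $B$.

Given the values of both currents on all edges, the values at the vertices are independent Poisson variables conditioned on their parities. Since (A) implies $h_x\ge\varepsilon$, we obtain the following.

**(M)** *Given the edge values, the marks are independent, and each vertex is unmarked with probability at most $\kappa$.*

## 3 Inhomogeneous boundary laws on graphs with cycles

### 3.1 Boundary laws with prescribed magnetizations

**Lemma 1.** *For all $H,H'\in\mathbb R$ there is a unique pair $(z,z')$ with $H=z+\varphi(z')$ and $H'=z'+\varphi(z)$. Moreover, there are $c>0$ and $\gamma\ge0$ such that for $s,s'\in\{-1,1\}$*
$$e^{\beta ss'}=c\,e^{\varphi(z')s+\varphi(z)s'}\big(1+\gamma(s-\tanh H)(s'-\tanh H')\big).\tag{3}$$

Given any profile $H:V\to\mathbb R$, let $(z_{xy},z_{yx})$ be the pair associated with $(H_x,H_y)$. Then $z$ solves (1) for the field
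$$\tilde h_x=H_x-\sum_{y\sim x}\varphi(z_{yx}).$$
The magnetization which this boundary law predicts at $x$ is $\tanh H_x$.

### 3.2 Going backwards from the free law

Under (A), the homogeneous recursion $z\mapsto h_x+(\deg x-1)\varphi(z)$ moves every $z\le0$ upwards by at least $\varepsilon$. Read backwards from $0$, it descends by at least $\varepsilon$ per step. On a general graph the neighbors of a vertex may lie in any of three consecutive shells, so we descend at the smaller speed $\eta$. For a finite nonempty set $\Lambda$ define
$$H_x=-\eta\,\big(\operatorname{dist}(x,\Lambda)-1\big)_+.\tag{4}$$

**Lemma 2.** *Assume (A). The boundary law with profile (4) belongs to a field satisfying $\tilde h_x\le h_x$ for all $x$.*

This is the only place where the full strength of (A) enters.

### 3.3 The screening property

**Proposition 1.** *Assume (A). Let $\Lambda\ne\emptyset$ and $\Lambda'\supset N_r(\Lambda)$ be finite, and let $\xi$ be arbitrary. The marginal of $\mu^\xi_{\Lambda'}$ on $\Lambda$ has a density with respect to $\mu_\Lambda$ of the form*
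$$W=\sum_A w_A\sigma_A,\qquad w_A\ge0,$$
*where $A$ runs over the sets of vertices of $\Lambda$ which have a neighbor outside $\Lambda$.*

## 4 Uniqueness and mixing up to the tree threshold

### 4.1 Main results

**Theorem 1.** *Assume (A). For all $v\in V$, $R\ge1$, finite $\Lambda'\supset B_{R+r}(v)$ and all $\xi,\xi'$,*
$$\big|\mu^\xi_{\Lambda'}(\sigma_v)-\mu^{\xi'}_{\Lambda'}(\sigma_v)\big|\le\kappa^R .$$
*In particular, the Gibbs measure is unique.*

**Theorem 2.** *Let $\beta>0$ and $h\in\mathbb R$. If the Ising model with parameters $(\beta,h)$ has a unique Gibbs measure on the $\Delta$-regular tree, then it has a unique Gibbs measure on every graph of maximal degree at most $\Delta$.*

**Theorem 3.** *Assume (A) and $h_x\le\bar h$ for all $x$. There is $T=T(\Delta,\beta,\varepsilon,\bar h)<\infty$ with the following properties.*

*i) The monotonically coupled continuous-time dynamics started from all plus and all minus satisfy*
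$$\mathbb P\big(\sigma^+_v(t)\ne\sigma_v^-(t)\big)\le2e^{1-t/T}\qquad\text{for all }v\in V,\ t\ge0 .$$

*ii) If $|V|=n<\infty$, the continuous-time dynamics has spectral gap at least $1/T$. The discrete-time dynamics is within total variation distance $1/4$ of $\mu$ after $2Tn\log(16en)$ steps, from any initial state.*

In the next two subsections we assume (A).

### 4.2 Ratio estimates

**Lemma 3.** *Let $\Lambda$ be finite and let $A,B\subset\Lambda$ be at distance at least $R\ge1$. Then*
$$(1-\kappa^R)^{|B|}\,\mu_\Lambda(\sigma_A\sigma_B)\le\mu_\Lambda(\sigma_A)\mu_\Lambda(\sigma_B)\le\mu_\Lambda(\sigma_A\sigma_B).$$

For finite $S$ put
$$U_S(\sigma)=\beta\sum_{e\cap S\neq\emptyset}\sigma_e+\sum_{x\in S}h_x\sigma_x .$$
We call a function $\psi$ of the spins in $N_1(S)$ *$S$-admissible* if $\psi e^{U_S}$ is of positive type. Such a function may take negative values.

**Lemma 4.** *Let $G$ be finite, $R\ge1$ and $\Lambda'=N_{R+1+r}(S)$. For every $S$-admissible $\psi$ and every $\xi$,*
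$$0\le\mu^\xi_{\Lambda'}(\psi)\le(1-\kappa^R)^{-2\Delta|S|}\,\mu(\psi).$$

By taking $R$ large, the exponential rate in $|S|$ can be made as small as we wish.

### 4.3 Decomposition of a single spin

**Proposition 2.** *There are $L$ and $C_0$, depending only on $\Delta,\beta,\varepsilon$, such that for finite $G$ and every $v$ there is a finite decomposition*
$$\sigma_v-\mu(\sigma_v)=F+\sum_\omega G_\omega$$
*with the following properties.*

*i) $\|F\|\le C_0$, and $F$ has conditional mean zero given the spins outside $B_L(v)$.*

*ii) $G_\omega$ depends only on the spins in a set $D_\omega$, and $\sum_\omega|D_\omega|\,\|G_\omega\|\le\frac12$.*

Write $\nabla_uf$ for the value of $f$ with $\sigma_u$ set to $+1$ minus its value with $\sigma_u$ set to $-1$.

**Proposition 3.** *Let $G$ be finite and $h_x\le\bar h$ for all $x$. There are $C_1=C_1(\Delta,\beta,\varepsilon,\bar h)$ and numbers $\rho_{vu}\ge0$ with $\sum_u\rho_{vu}\le\frac12$ such that, for all $v$ and all increasing $f$,*
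$$\operatorname{Cov}_\mu(f,\sigma_v)\le C_1\sum_{u\in B_L(v)}\mu(\nabla_uf)+\sum_u\rho_{vu}\operatorname{Cov}_\mu(f,\sigma_u).\tag{5}$$

## 5 Applications: the mixing threshold and general two-spin ferromagnets

### 5.1 The worst-case mixing time

For $\beta>\beta_c$, solving $(\Delta-1)\varphi'(y)=1$ gives
$$h_c(\beta,\Delta)=(\Delta-1)\operatorname{artanh}(\theta t)-\operatorname{artanh}t,\qquad t^2=\frac{(\Delta-1)\theta-1}{(\Delta-1)\theta-\theta^2}.$$

**Corollary 1.** *Let $\beta>\beta_c$. Consider the largest mixing time of discrete-time Glauber dynamics in a homogeneous field $h$, over $n$-vertex graphs of maximal degree at most $\Delta$. It is $O(n\log n)$ if $|h|>h_c(\beta,\Delta)$, and exponential in $n$ if $|h|<h_c(\beta,\Delta)$.*

Only the first statement is new. The second is the theorem of [KPPY24] that, for $\beta>\beta_c$ and $|h|<h_c$, the mixing time on a uniformly random $\Delta$-regular graph is $e^{\Omega(n)}$ with high probability. We make no claim about the mixing time at $|h|=h_c$.

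### 5.2 Ferromagnetic two-spin systems

Give an edge the weight $b$ if both spins are plus, $c$ if both are minus, and $1$ otherwise, where $b,c>0$ and $bc>1$. Give each plus spin the activity $\lambda>0$. This is the Ising model with $\beta=\frac14\log(bc)$ and with the field
$$h^{(k)}=\tfrac12\log\lambda+\tfrac k4\log(b/c)$$
at vertices of degree $k$.

**Corollary 2.** *i) If this system has a unique Gibbs measure on the $\Delta$-regular tree, it has a unique Gibbs measure on every $\Delta$-regular graph.*

*ii) Let $\mathcal D\subset\{1,\dots,\Delta\}$. Suppose that $h^{(k)}>h_c(\beta,k)$ for all $k\in\mathcal D$, or that $h^{(k)}<-h_c(\beta,k)$ for all $k\in\mathcal D$. Then uniqueness and the conclusions of Theorem 3 hold uniformly over all graphs with degrees in $\mathcal D$.*

Part i) is the ferromagnetic case of the question in [Sl08].

## 6 Proofs

### 6.1 Proofs for Section 3

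**Proof of Lemma 1.** The map $(z,z')\mapsto(H-\varphi(z'),H'-\varphi(z))$ is a contraction, so it has a unique fixed point.

Let $p(s,s')$ be the probability distribution proportional to $e^{\beta ss'+zs+z's'}$. Summing out one variable shows that its marginals are proportional to $e^{Hs}$ and $e^{H's'}$. Like every distribution on $\{-1,1\}^2$, it equals the product of its marginals times $1+\gamma(s-\tanh H)(s'-\tanh H')$, where $\gamma$ is the covariance divided by the product of the variances. We have $\gamma\ge0$ because $\beta>0$. Dividing by $e^{zs+z's'}$ gives (3). ∎

**Proof of Lemma 2.** Fix $x$, put $k=\deg x$, and let $z_0\le0$ solve $z_0+\varphi(z_0)=H_x$. For $y\sim x$ the defining equations give
$$z_{xy}-z_0=-\big(\varphi(z_{yx})-\varphi(z_0)\big),\qquad z_{yx}-z_0=H_y-H_x-\big(\varphi(z_{xy})-\varphi(z_0)\big).$$
Since $|H_y-H_x|\le\eta$, we get $|z_{yx}-z_0|\le\eta+\theta^2|z_{yx}-z_0|$. Thus $|z_{yx}-z_0|\le\eta\cosh^2\beta=\varepsilon/\Delta$, and
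$$\tilde h_x\le H_x-k\varphi(z_0)+\varepsilon=(k-1)\varphi(|z_0|)-|z_0|+\varepsilon\le h_c(\beta,k)+\varepsilon\le h_x.\qquad∎$$

**Proof of Proposition 1.** Take the profile (4), and put $m_x=\tanh H_x\le0$ and $\delta_x=\sigma_x-m_x$. Apply (3) to every edge which lies in $\Lambda'$ but not in $\Lambda$. Call this set of edges $E'$.

An edge meeting $\Lambda$ has $H=0$ at both ends, so its $z$-values vanish. Hence no additional field arises on $\Lambda$, and $\delta_x=\sigma_x$ there. A vertex $x\in\Lambda'\setminus\Lambda$ receives the total field
$$g_x=h_x+\sum_{y\sim x,\ y\in\Lambda'}\varphi(z_{yx})+\beta\sum_{y\sim x,\ y\notin\Lambda'}\xi_y .$$

We claim that $g_x\ge H_x$. If all neighbors of $x$ lie in $\Lambda'$, then $g_x=h_x+H_x-\tilde h_x\ge H_x$ by Lemma 2. Otherwise $\operatorname{dist}(x,\Lambda)\ge r$, and $g_x\ge-\Delta\beta\ge H_x$.

Let $\mathsf E$ denote expectation over independent spins on $\Lambda'\setminus\Lambda$ with laws proportional to $e^{g_x\sigma_x}$. Up to a positive constant, the required density is
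$$\mathsf E\prod_{\{x,y\}\in E'}\big(1+\gamma_{xy}\delta_x\delta_y\big).\tag{6}$$

Let $p_\pm$ be the probabilities of $\sigma_x=\pm1$ under $\mathsf E$. The inequality $g_x\ge H_x$ says that $\mathsf E\delta_x\ge0$, that is,
$$p_+(1-m_x)\ge p_-(1+m_x).$$
Also $1-m_x\ge1+m_x>0$. Therefore $p_+(1-m_x)^j\ge p_-(1+m_x)^j$ for all $j\ge1$, and all moments $\mathsf E\delta_x^j$ are nonnegative.

Now expand the product in (6). Each term is a product of $\gamma$'s, of such moments, and of spins at endpoints in $\Lambda$ of edges of $E'$. This is the stated form. ∎

### 6.2 Proofs for Section 4

**Proof of Lemma 3.** We use (2). The upper bound is immediate, and it remains to estimate $\mathbf P^{A\cup B}(\mathcal F_B)$ from below.

A cluster without marked vertices contains an even number of points of $A\cup B$. If it violates $\mathcal F_B$, it therefore meets both $A$ and $B$, and so it has more than $R$ vertices. Given the edge values, at most $|B|$ clusters meet both sets. By (M), they independently contain a marked vertex with probability at least $1-\kappa^R$ each. ∎

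**Proof of Theorem 1.** Apply Proposition 1 to $\Lambda=B_R(v)$. Then
$$\mu^\xi_{\Lambda'}(\sigma_v)=\frac{\sum_Aw_A\,\mu_\Lambda(\sigma_A\sigma_v)}{\sum_Aw_A\,\mu_\Lambda(\sigma_A)},$$
where all points of the sets $A$ are at distance $R$ from $v$. Lemma 3 with $B=\{v\}$ gives
$$(1-\kappa^R)\,\mu^\xi_{\Lambda'}(\sigma_v)\le\mu_\Lambda(\sigma_v)\le\mu^\xi_{\Lambda'}(\sigma_v).$$
So $\mu^\xi_{\Lambda'}(\sigma_v)$ lies in the interval $[\mu_\Lambda(\sigma_v),\mu_\Lambda(\sigma_v)+\kappa^R]$, which does not depend on $\xi$.

It follows that the plus and minus states have the same one-site marginals. They are stochastically ordered and bound all Gibbs measures from above and below, so the Gibbs measure is unique. ∎

**Proof of Theorem 2.** By spin flip we may assume $h\ge0$. Uniqueness on the tree means that either $h>h_c(\beta,\Delta)$, or $h=0$ and $(\Delta-1)\theta\le1$. In the first case (A) holds and Theorem 1 applies.

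The second case is known, and we recall the argument. By Weitz's construction [We06], the marginal at $v$ equals the root marginal on the tree of self-avoiding walks from $v$. Certain leaves of this tree are pinned independently of the boundary condition. Two boundary conditions outside $B_j(v)$ thus give pinnings which agree up to depth $j$.

We have $\varphi(a+2y)-\varphi(a)\le2\varphi(y)$ for $y\ge0$. Hence, along the recursion (1), half the difference of the two solutions is bounded by the iterates of $y\mapsto(\Delta-1)\varphi(y)$ started at $\infty$. These tend to zero when $(\Delta-1)\theta\le1$. ∎

**Proof of Lemma 4.** Apply Proposition 1 to $\Lambda=N_{R+1}(S)$, and let $\langle\cdot\rangle$ denote expectation under $\mu_{\Lambda\setminus S}$. Summing $\psi e^{U_S}$ and $e^{U_S}$ over the spins in $S$ gives functions
$$\sum_{B\subset\partial S}t_B\sigma_B\qquad\text{and}\qquad\sum_{B\subset\partial S}s_B\sigma_B$$
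with $t_B,s_B\ge0$. Consequently
$$\mu^\xi_{\Lambda'}(\psi)=\frac{\sum_{A,B}w_At_B\langle\sigma_A\sigma_B\rangle}{\sum_{A,B}w_As_B\langle\sigma_A\sigma_B\rangle}.$$
Here $\operatorname{dist}(A,B)\ge R$ and $|B|\le\Delta|S|$. Put
$$\alpha=(1-\kappa^R)^{\Delta|S|},\qquad\tau=\frac{\sum_Bt_B\langle\sigma_B\rangle}{\sum_Bs_B\langle\sigma_B\rangle}\ge0 .$$
Lemma 3, applied in the numerator and in the denominator, gives $\alpha\tau\le\mu^\xi_{\Lambda'}(\psi)\le\tau/\alpha$. The number $\tau$ does not depend on $\xi$. Averaging the lower bound over $\xi$ yields $\alpha\tau\le\mu(\psi)$, and the claim follows. ∎

**Proof of Proposition 2.** Choose first $R\ge1$ and then $k\ge2$ so large that
$$(1-\kappa^R)^{-2\Delta}\le\kappa^{-1/2},\qquad 2k\,\Delta^{R+r+2}\,\kappa^{k/2}\le\tfrac12 .\tag{7}$$
Put $L=k+R+r$.

*Step 1: exploration.* Fix an order on the edges, and start with $S=\{v\}$ and $O=K=\emptyset$. As long as $|S|<k$ and some edge outside $K$ has exactly one endpoint in $S$, take the first such edge and make one of two choices:

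- declare it closed and add it to $K$;
- declare it open, add it to $O$, and add its outer endpoint to $S$.

This defines a binary decision tree with at most $2^{\Delta k}$ leaves $\omega=(S,O,K)$. At each leaf, $O$ is a spanning tree of $S$. We call $\omega$ *long* if $|S|=k$ and *short* otherwise. For short $\omega$, all edges leaving $S$ belong to $K$.

Let $\sigma'$ be a second configuration. Put $a_e=e^{-\beta(\sigma_e+\sigma'_e)}$ and
$$X_\omega=\prod_{x\in S}e^{-h_x(\sigma_x+\sigma'_x)}\prod_{e\in K}a_e\prod_{e\in O}(1-a_e).$$
We claim that
$$\sigma_v-\sigma'_v=\sum_\omega(\sigma_v-\sigma'_v)X_\omega.\tag{8}$$
Indeed, the products over $K$ and $O$ sum to one over the leaves of the decision tree. A term can be nonzero only if $\sigma_v=-\sigma_v'$ and $\sigma_e=\sigma'_e$ for all $e\in O$. In that case $\sigma=-\sigma'$ on all of $S$, so the product over $S$ equals one.

Define
$$\psi^1_\omega(\sigma)=\int\sigma_vX_\omega\,\mu(d\sigma'),\qquad\psi^2_\omega(\sigma)=\int\sigma'_vX_\omega\,\mu(d\sigma'),\qquad\psi_\omega=\psi_\omega^1-\psi_\omega^2 .$$
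By (8), $\sigma_v-\mu(\sigma_v)=\sum_\omega\psi_\omega$. The same argument shows that $\|\psi_\omega\|\le2e^{2\beta\Delta k}$.

*Step 2: short leaves.* For short $\omega$, the factor $X_\omega$ cancels the fields on $S$ and the interactions across the boundary of $S$, in both copies. Thus $X_\omega\,\mu(\sigma)\mu(\sigma')$ is invariant under flipping both $\sigma$ and $\sigma'$ on $S$, whereas $\sigma_v-\sigma_v'$ changes sign. It follows that $\psi_\omega$ has conditional mean zero given the spins outside $S$.

*Step 3: the total weight of long leaves.* For every $\omega$,
$$X_\omega\,e^{U_S(\sigma)+U_S(\sigma')}=\prod_{e\in O}\big(e^{\beta(\sigma_e+\sigma'_e)}-1\big)\prod_{\substack{e\cap S\ne\emptyset\\ e\notin O\cup K}}e^{\beta(\sigma_e+\sigma_e')}.\tag{9}$$
The right side is of positive type in $(\sigma,\sigma')$. Multiply it by $\sigma_v$ or $\sigma'_v$ and sum over $\sigma'$ against the remaining ferromagnetic weight. Griffiths' first inequality then shows that $\psi_\omega^1$ and $\psi_\omega^2$ are $S$-admissible.

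Expanding (9) and the remaining weights in currents gives
$$\mu(\psi_\omega^1)=\mu(\sigma_v)\,\mathbf P^{\{v\}}\big(O\text{ is open},\ K\text{ is closed},\ S\text{ is unmarked}\big).$$
By symmetry between the two copies, $\mu(\psi^2_\omega)=\mu(\psi^1_\omega)$. The events that $O$ is open and $K$ is closed are disjoint for different leaves, and they depend only on the edge values. Hence (M) implies
$$\sum_{\omega\text{ long}}\big(\mu(\psi^1_\omega)+\mu(\psi^2_\omega)\big)\le2\kappa^k.\tag{10}$$

*Step 4: averaging the long leaves.* For long $\omega$, let $G_\omega$ be the conditional expectation of $\psi_\omega$ given the spins outside $N_{R+1+r}(S)$. It depends only on the spins in $D_\omega=\partial N_{R+1+r}(S)$, and $|D_\omega|\le k\Delta^{R+r+2}$. Lemma 4 and the first inequality in (7) give
$$\|G_\omega\|\le\kappa^{-k/2}\big(\mu(\psi^1_\omega)+\mu(\psi^2_\omega)\big).$$
Together with (10) and the second inequality in (7), this proves ii).

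Finally put
$$F=\sum_{\omega\text{ short}}\psi_\omega+\sum_{\omega\text{ long}}(\psi_\omega-G_\omega).$$
All sets $N_{R+1+r}(S)$ lie in $B_L(v)$. So i) holds with $C_0=2^{\Delta k+2}e^{2\beta\Delta k}$. ∎

**Proof of Proposition 3.** The function $\|G_\omega\|\sum_{u\in D_\omega}\sigma_u-G_\omega$ is increasing. By the FKG inequality,
$$\operatorname{Cov}_\mu(f,G_\omega)\le\|G_\omega\|\sum_{u\in D_\omega}\operatorname{Cov}_\mu(f,\sigma_u).$$
This gives the second term of (5), with $\rho_{vu}=\sum_{\omega:\,u\in D_\omega}\|G_\omega\|$.

To treat $F$, write $B=B_L(v)$. Let $f^\pm$ be $f$ with all spins in $B$ set to $\pm1$. Since $\mu(F)=\mu(f^-F)=0$,
$$\operatorname{Cov}_\mu(f,F)=\mu\big((f-f^-)F\big)\le C_0\,\mu(f^+-f^-).$$

Raising the spins of $B$ one at a time expresses $f^+-f^-$ as a sum over $u\in B$ of terms $\nabla_uf$, each evaluated at a prescribed pattern on $B$. Every single-spin conditional probability is at least
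$$q=\big(1+e^{2(\Delta\beta+\bar h)}\big)^{-1}.$$
Hence every pattern on $B$ has conditional probability at least $q^{|B|}$ given the outside spins. As $\nabla_uf\ge0$, we conclude that
$$\mu(f^+-f^-)\le q^{-|B|}\sum_{u\in B}\mu(\nabla_uf).$$
Since $|B|\le\Delta^{L+1}$, the proof is complete. ∎

**Proof of Theorem 3.** Suppose first that $G$ is finite, and let $P_t$ be the continuous-time semigroup. For increasing $f$ the function $f_t=P_tf$ is increasing. Put
$$c_u(t)=\operatorname{Cov}_\mu(f_t,\sigma_u)\ge0,\qquad M(t)=\max_uc_u(t).$$

Let $p_u$ be the conditional probability of $\sigma_u=1$ given the other spins. In the Dirichlet form of $f_t$ and $\sigma_u$ only the update at $u$ contributes, so
$$-c_u'(t)=\mu\big(2p_u(1-p_u)\nabla_uf_t\big)\ge q\,\mu(\nabla_uf_t)\ge0 .\tag{11}$$
In particular $c_u$ is nonincreasing. The integrals $\Phi_u(t)=\int_t^\infty c_u(s)\,ds$ are finite because the chain is finite and irreducible.

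Apply (5) to $f_s$, insert (11), and integrate over $s\ge t$. This gives
$$\Phi_v(t)\le\frac{C_1}q\sum_{u\in B_L(v)}c_u(t)+\frac12\max_u\Phi_u(t).$$
Taking the maximum over $v$ we obtain
$$\max_v\Phi_v(t)\le C_2M(t),\qquad C_2=2C_1\Delta^{L+1}/q .$$
Let $T=eC_2$. Since $T\,c_v(t+T)\le\Phi_v(t)$, we have $M(t+T)\le M(t)/e$. Therefore
$$M(t)\le e^{1-t/T}M(0).\tag{12}$$

Now let $f$ be the density with respect to $\mu$ of the point mass at all plus. By reversibility $c_v(t)=\mathbb E\sigma_v^+(t)-\mu(\sigma_v)$, and $M(0)\le2$. Taking instead the negative of the density of the point mass at all minus gives $c_v(t)=\mu(\sigma_v)-\mathbb E\sigma_v^-(t)$. Adding the two instances of (12) yields
$$\mathbb E\big(\sigma^+_v(t)-\sigma_v^-(t)\big)\le4e^{1-t/T},$$
which is i).

For infinite $G$, apply this to the subgraphs induced by growing balls. They satisfy (A) because $h_c(\beta,k)$ is nondecreasing in $k$. At fixed $v$ and $t$ their dynamics converge to the dynamics on $G$, by finite speed of propagation. This proves i) in general.

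For ii), the monotone coupling bounds the total variation distance at time $t$ by $2ne^{1-t/T}$. So the spectral gap is at least $1/T$.

Let $D(j)$ be the expected number of disagreements between the two extreme discrete-time chains after $j$ steps. It is nonincreasing in $j$, because their laws decrease and increase stochastically, respectively. The number of updates up to time $t$ is Poisson with mean $nt$, so it is at most $2nt$ with probability at least $1/2$. Hence $D(\lfloor2nt\rfloor)\le4ne^{1-t/T}$, and this equals $1/4$ at $t=T\log(16en)$. ∎

### 6.3 Proofs for Section 5

**Proof of Corollaries 1 and 2.** After a global spin flip if necessary, the hypotheses of the first statement of Corollary 1 and of Corollary 2 ii) imply (A). Both $\varepsilon$ and $\bar h$ can be chosen independently of the graph, so Theorems 1 and 3 apply. Disconnected graphs are covered as well, since the bound in Theorem 3 i) holds on each component.

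On a $\Delta$-regular graph the field $h^{(\Delta)}$ is homogeneous, so Corollary 2 i) follows from Theorem 2. ∎
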